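\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title[$\varphi$-functionals without ellipticity]{Lipschitz regularity for $\varphi$-functionals without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J60, 35J70}
\keywords{Regularity, $\varphi$-functionals, nonuniform ellipticity, $\omega$-minima}

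\begin{document}

\begin{abstract}
We prove that scalar local minimizers of $\int\varphi(|Du|)\,dx$ are locally Lipschitz for every convex, superlinear function $\varphi$. No ellipticity, differentiability or doubling condition is assumed. The same holds for vector-valued minimizers as soon as $\varphi(q|Du|)$ is locally integrable for some $q>1$, or $\varphi$ satisfies a weak growth condition, valid for all doubling functions and all iterated exponentials. Some restriction is necessary in the vectorial case: we exhibit a smooth, strictly convex, superlinear $\varphi$ with an unbounded local minimizer.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper deals with the Lipschitz regularity of local minimizers of
\begin{equation}\label{F}
W^{1,1}_{\loc}(\Omega,\R^N)\ni w\mapsto\mathcal F(w,\Omega):=\int_\Omega\varphi(|Dw|)\,dx,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$ and $N\ge1$. On $\varphi$ we impose only what the direct method requires:
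\begin{equation}\label{phi}
\varphi\colon[0,\infty)\to[0,\infty)\ \text{is convex},\qquad\varphi(0)=0,\qquad\lim_{t\to\infty}\frac{\varphi(t)}{t}=\infty .
\end{equation}

For $\varphi(t)=t^p$, interior regularity goes back to Ural'tseva \cite{Ur} and Uhlenbeck \cite{Uh}. Under the uniform ellipticity condition $t\varphi''(t)\sim\varphi'(t)$ it is due to Lieberman \cite{Li} in the scalar case and to Diening, Stroffolini and Verde \cite{DSV} in the vectorial one; see \cite{Ok} for recent work on such systems. These estimates for \eqref{F} are the starting point of the perturbation theory for non autonomous functionals and $\omega$-minima, as developed by De Filippis \cite{D1}.

How far uniform ellipticity can be relaxed is a central question in the theory of nonstandard growth, starting with Ladyzhenskaya and Ural'tseva \cite{LU} and Marcellini \cite{M1,M2}. Nearly linear growth is treated in \cite{MS}, and general conditions allowing for slow or fast growth are given in \cite{MP,BM,DM}. These results all require pointwise bounds on $\varphi''(t)$, in terms of $t$ and $\varphi'(t)$, for large $t$. The method of Fonseca and Fusco \cite{FF} dispenses with second derivatives, but keeps uniform convexity. For a general convex integrand and $N=1$, minimizers are known to be locally bounded \cite{Ci}, and Lipschitz bounds follow from special boundary data, see \cite{Ce,BB}.

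We show that ellipticity plays no role in the Lipschitz regularity of \eqref{F}. In the statement, $\varphi'$ is the right derivative. We also use the following condition, depending on $\gamma>0$: for every $\Lambda>1$ there is $C_\Lambda$ such that
\begin{equation}\label{G}
\varphi(\Lambda t)\le\exp\big(C_\Lambda(1+\varphi(t))^{\gamma}\big)\quad\text{for all }t\ge0 .
\end{equation}
It holds, for every $\gamma>0$, if $\varphi$ is doubling, if $\varphi$ is bounded above by a polynomial, or if $\varphi$ grows like a finite iterated exponential of a power of $t$.

\begin{theorem}\label{lip}
Let $u$ be a local minimizer of \eqref{F} under assumption \eqref{phi}. Then $u\in W^{1,\infty}_{\loc}(\Omega,\R^N)$ in each of the following cases:
\begin{itemize}
\item[(a)] $N=1$;
\item[(b)] $\varphi(q|Du|)\in L^1_{\loc}(\Omega)$ for some $q>1$;
\item[(c)] $\varphi$ satisfies \eqref{G} with $\gamma=1/(7n)$.
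\end{itemize}
Moreover, there is $c=c(n)$ with the following property. If $B_R\Subset\Omega$, $\varphi(\lambda)>0$ and
\begin{equation}\label{mean}
\fint_{B_R}\varphi(2|Du|)\,dx\le\varphi(\lambda),
\end{equation}
then
\begin{equation}\label{est}
\|Du\|_{L^\infty(B_{R/2})}\le4T\quad\text{for every $T$ such that }\ \varphi'(T)\ge c\,\varphi'(c\lambda).
\end{equation}
When $N=1$, the factor $2$ in \eqref{mean} can be dropped.
\end{theorem}

Thus $\varphi$ may have corners and affine pieces at arbitrarily large values of $t$, and $\varphi''$ may be a singular measure. The constant in \eqref{est} depends neither on $\varphi$ nor on $N$. Condition (b) is obviously necessary as well, so it characterizes the locally Lipschitz minimizers.

The conclusion cannot be improved to $C^1$. Indeed, if $\varphi$ is affine on an interval, any scalar function of $x_1$ with slope in that interval is a minimizer. Superlinearity cannot be dropped either, as $\varphi(t)=t$ shows; see \cite{D2} for a recent example of area type. One might expect the restrictions (b) and (c) to be technical. They are not.

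\begin{theorem}\label{cex}
Let $n\ge3$ and $N\ge2$. There is $\varphi\in C^\infty([0,\infty))$ with $\varphi''>0$, satisfying \eqref{phi} and \eqref{G} with $\gamma=3/(n-2)$, such that \eqref{F} has a local minimizer which is not locally Lipschitz. If $n\ge4$, this minimizer is not locally bounded.
\end{theorem}

In particular, the order $1/n$ of the exponent in (c) is optimal. To our knowledge, this is the first example of an irregular minimizer of a superlinear, convex functional of the form \eqref{F}.

In the Orlicz setting of \cite{D1}, Theorem \ref{lip} gives the usual reference estimate without any assumption on $\varphi''$, and this transfers to $\omega$-minima.

\begin{corollary}\label{om}
Let $\varphi$ satisfy \eqref{phi} and, for some $1<p_1\le p_2$ and $C_0\ge1$,
\begin{equation}\label{dbl}
C_0^{-1}\Lambda^{p_1}\varphi(t)\le\varphi(\Lambda t)\le C_0\Lambda^{p_2}\varphi(t)\quad\text{for all }t\ge0,\ \Lambda\ge1.
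\end{equation}
Then local minimizers of \eqref{F} satisfy
\begin{equation}\label{ref}
\|\varphi(|Du|)\|_{L^\infty(B_{R/2})}\le c\fint_{B_R}\varphi(|Du|)\,dx,\qquad c=c(n,p_1,p_2,C_0),
\end{equation}
and $\omega$-minimizers of \eqref{F} belong to $C^{0,\beta}_{\loc}(\Omega,\R^N)$ for every $\beta<1$.
\end{corollary}

Let us describe the proof of Theorem \ref{lip}. Set $t=|Du|$ and $s=\varphi'(t)$. The differentiated system controls the derivatives of $t$ only along the level sets of $u$, and those of $s$ only across them. A De Giorgi iteration therefore gains only when both $t$ and $s$ increase between consecutive levels. If the graph of $\varphi'$ resembles a staircase, there is no convergent sequence of such levels.

We use instead levels for $\log s$ which depend on the point through $|x|^2$ and $|u|^2$, as in Bernstein's classical method. On the vertical parts of the graph, the term $|u|^2$ makes this barrier coercive. The horizontal parts produce errors, which are linear in the increment of $t$. We show that this increment is small by testing the system with the difference between $u$ and a mollification of $u$. Neither estimate involves $\varphi''$.

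Section \ref{not} fixes the setting. Section \ref{pre} contains some pointwise identities and an approximation scheme, and Section \ref{basic} contains bounds for $u$ and for the stress. Theorem \ref{lip} and Corollary \ref{om} are proved in Section \ref{p1}, and Theorem \ref{cex} in Section \ref{p2}.

\section{Notation and main assumptions}\label{not}

Unless otherwise stated, $c\ge1$ denotes a constant depending only on $n$, which may change at each occurrence. We write $B_r(x)$ for open balls, $|\cdot|$ for the Euclidean norm of vectors and matrices, and $a_+=\max\{a,0\}$. Repeated indices are summed.

\subsection{Minima and $\omega$-minima}
A map $u\in W^{1,1}_{\loc}(\Omega,\R^N)$ with $\varphi(|Du|)\in L^1_{\loc}(\Omega)$ is an \emph{$\omega$-minimizer} of \eqref{F} if
\[
\mathcal F(u,B_r)\le(1+\omega(r))\,\mathcal F(w,B_r)\quad\text{for all }B_r\Subset\Omega,\ w\in u+W^{1,1}_0(B_r,\R^N).
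\]
Here $\omega\ge0$ is nondecreasing and $\omega(r)\to0$ as $r\to0$. The map is a \emph{local minimizer} if this holds with $\omega\equiv0$. For $\tau\ge0$ and $\lambda,\eps>0$, convexity gives
\begin{gather}
\varphi(\tau)\le\tau\varphi'(\tau)\le\varphi(2\tau),\qquad\varphi'(\lambda)(\tau-\lambda)_+\le\varphi(\tau),\label{cv1}\\
\lambda\varphi'(\tau)\le\eps\tau\varphi'(\tau)+\lambda\varphi'(\lambda/\eps).\label{cv2}
\end{gather}

\subsection{Regular functions and solutions}
We call $\varphi$ \emph{regular} if it is smooth, $\varphi(0)=\varphi'(0)=0$, $\varphi''>0$, and $\varphi''$ is constant near zero and near infinity. In this case local minimizers are $C^{1,\alpha}$ by \cite[Theorem 1.1]{DSV}, hence smooth by Schauder theory. Given such a map $u$, we put
\[
t:=|Du|,\qquad s:=\varphi'(t),
\]
and, on the set $\{t>0\}$,
\[
\sigma:=\log s,\qquad\nu:=Du/t\in\R^{N\times n},\qquad g:=\nu^T\nu\in\R^{n\times n}.
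\]
Note that $0\le g\le I$ and $\operatorname{tr}g=1$, so $|g|^2\ge1/n$. The Euler--Lagrange system is
\begin{equation}\label{EL}
\dv(s\nu)=0,
\end{equation}
with $s\nu=0$ where $t=0$. By a \emph{solution in a ball} we mean a smooth solution of \eqref{EL}, for a regular $\varphi$, in a neighborhood of the closed ball. The scaling
\begin{equation}\label{sc}
\tilde u(x)=\frac{u(x_0+rx)}{\lambda r},\qquad\tilde\varphi(\tau)=\frac{\varphi(\lambda\tau)}{\lambda\varphi'(\lambda)}
\end{equation}
preserves solutions. It gives $\tilde\varphi'(1)=1$, $\tilde t=t/\lambda$ and $\tilde s=s/\varphi'(\lambda)$.

\section{Preliminary results}\label{pre}

\subsection{Pointwise identities}
The first lemma is the usual Bochner identity, written so that $\varphi''$ does not appear.

\begin{lemma}\label{id}
Let $u$ be a solution and define $J:=t\,gDs+s(I-g)Dt$. On $\{t>0\}$,
\begin{equation}\label{id1}
|\nu D\sigma|\le c|D\nu|,\qquad|J|\le c\,st|D\nu|,\qquad J\cdot Dt\ge0,\qquad\dv J\ge st|D\nu|^2 .
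\end{equation}
\end{lemma}

\begin{proof}
Let $\nu_i\in\R^N$ be the columns of $\nu$. By \eqref{EL} we have $\nu D\sigma=-\partial_i\nu_i$, which gives the first inequality.

Multiply $\partial_k(t\nu_i)=\partial_i(t\nu_k)$ by $\nu_k$ and sum over $k$. Since $|\nu|=1$, we get
\[
t\,\nu_k\cdot\partial_k\nu_i=((I-g)Dt)_i .
\]
This identity and the first inequality give the second one. The third holds because $Ds$ is a nonnegative multiple of $Dt$.

The same identity shows that $J_i=\partial_k(s\nu_i)\cdot\partial_ku$. Hence, by \eqref{EL},
\[
\dv J=\partial_k(s\nu_i)\cdot\partial_k(t\nu_i)=Ds\cdot Dt+st|D\nu|^2\ge st|D\nu|^2.\qedhere
\]
\end{proof}

We shall also use Chebyshev's inequality: if $f_1,f_2$ are nondecreasing functions of $t$, then
\begin{equation}\label{cheb}
\int_Af_1\,dx\int_Af_2\,dx\le|A|\int_Af_1f_2\,dx .
\end{equation}
It follows by integrating $(f_1(x)-f_1(y))(f_2(x)-f_2(y))\ge0$ over $A\times A$.

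\subsection{Approximation}
Minimizers need not be unique under \eqref{phi}. For this reason we pass to the limit in bounds for the stress, rather than for the gradient. The duality argument in (ii) below is in the spirit of \cite{CKP}.

\begin{lemma}\label{app}
Let $u$ be a local minimizer under \eqref{phi}, and let $B\Subset\Omega$ be a ball. Let $q\ge1$ be such that $\varphi(q|Du|)$ is integrable near $\overline B$. There are regular functions $\varphi_j$ and corresponding solutions $v_j\in C^\infty(B,\R^N)$, with $t_j=|Dv_j|$ and $s_j=\varphi_j'(t_j)$, having the following properties.
\begin{itemize}
\item[(i)] $\varphi_j\to\varphi$ locally uniformly, and $\varphi_j'\to\varphi'$ pointwise on $(0,\infty)$. If $\varphi$ satisfies \eqref{G}, so does $\varphi_j$ for large $j$, with constants independent of $j$.
\item[(ii)] $\limsup_j\int_B\varphi_j(t_j)\,dx\le\mathcal F(u,B)$. If $q>1$, then also
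\[
\limsup_j\int_Bs_jt_j\,dx\le\frac1{q-1}\int_B\varphi(q|Du|)\,dx .
\]
\item[(iii)] If $s_j\le S$ in a ball $B'\subset B$ for all large $j$, and $\varphi'(T)>S$, then $|Du|\le T$ a.e.\ in $B'$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $h_j(\tau)=\varphi'(\min\{\tau,j\})$ for $\tau\ge1/j$, and $h_j(\tau)=0$ for $\tau<1/j$. Fix $0\le\zeta\in C_c^\infty(0,1)$ with integral one, and define
\[
\varphi_j(0)=0,\qquad\varphi_j'(\tau)=\frac\tau j+\int_0^1h_j\Big(\tau+\frac{\tau y}{j}\Big)\zeta(y)\,dy .
\]
These functions are regular and converge as stated in (i). Moreover,
\begin{equation}\label{hj}
h_j(\tau)\le\varphi_j'(\tau)\le\tau+\varphi'(\min\{2\tau,j\}).
\end{equation}
For $\tau\ge1$ put $\tau'=\min\{\tau,j\}$. If $j$ is large, \eqref{hj} and \eqref{cv1} give
\[
\tau+\varphi(\tau')\le C(1+\varphi_j(\tau)),\qquad\varphi_j(\Lambda\tau)\le\Lambda\tau\big(\Lambda\tau+\varphi(4\Lambda\tau')\big),
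\]
with $C$ independent of $j$. This proves the claim about \eqref{G}.

Let $u_j$ be mollifications of $u$. We let the mollification parameter tend to zero so slowly that $\varphi_j-\varphi\to0$ uniformly on $[0,q\|Du_j\|_{L^\infty(B)}]$. By Jensen's inequality,
\begin{equation}\label{jen}
\limsup_j\int_B\varphi_j(\Lambda|Du_j|)\,dx\le\int_B\varphi(\Lambda|Du|)\,dx,\qquad\Lambda\in\{1,q\}.
\end{equation}
Let $v_j$ minimize $\int_B\varphi_j(|Dw|)\,dx$ in $u_j+W^{1,2}_0(B,\R^N)$. The first part of (ii) follows from \eqref{jen}. Testing the system for $v_j$ with $v_j-u_j$ and using the convexity of $\varphi_j$, we obtain
\[
q\int_Bs_jt_j\,dx\le\int_Bs_j\,q|Du_j|\,dx\le\int_B\big(s_jt_j+\varphi_j(q|Du_j|)\big)\,dx,
\]
which gives the second part.

By \eqref{hj}, for $j\ge M$ we have
\[
\varphi_j(\tau)\ge\int_0^\tau\varphi'(\min\{y,M\})\,dy-\varphi(1/j).
\]
Therefore $\{Dv_j\}$ is equi-integrable, and every weak limit $v$ of $\{v_j\}$ belongs to $u+W^{1,1}_0(B,\R^N)$. By lower semicontinuity and the minimality of $u$,
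\[
\liminf_j\int_B\varphi_j(t_j)\,dx\ge\mathcal F(u,B).
\]
Together with \eqref{jen} and the system for $v_j$, this yields
\begin{align*}
\int_B\int_0^{|Du_j|}(\varphi_j'(\tau)-s_j)_+\,d\tau\,dx
&\le\int_B\big[\varphi_j(|Du_j|)-\varphi_j(t_j)-s_j(|Du_j|-t_j)\big]\,dx\\
&\le\int_B\big[\varphi_j(|Du_j|)-\varphi_j(t_j)\big]\,dx\to0 .
\end{align*}
In the situation of (iii), Fatou's lemma gives $\int_0^{|Du|}(\varphi'-S)_+\,d\tau=0$ a.e.\ in $B'$. Hence $|Du|\le T$ a.e.\ in $B'$.
\end{proof}

\section{Basic regularity results}\label{basic}

In this section $\varphi$ is regular and $u$ is a solution. We begin with a Caccioppoli inequality for the direction of the gradient.

\begin{lemma}\label{cac}
Let $\eta$ be Lipschitz with compact support. Let $\chi\ge0$ be nondecreasing, Lipschitz and zero near the origin. Then
\begin{equation}\label{cac1}
\int\eta^2\big(\chi(t)\,st|D\nu|^2+J\cdot D(\chi(t))\big)\,dx\le c\int\chi(t)\,st\,|D\eta|^2\,dx .
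\end{equation}
In particular, if $A=\{t>\tau\}$ or $A=\{t\ge\tau\}$ with $\tau>0$, then
\begin{equation}\label{cac2}
\int_A\eta^2st|D\nu|^2\,dx\le c\int_Ast\,|D\eta|^2\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Multiply the last inequality in \eqref{id1} by $\eta^2\chi(t)$ and integrate by parts. The bound on $|J|$ and Young's inequality give \eqref{cac1}. Both terms on its left side are nonnegative, so \eqref{cac2} follows by approximating the indicator function of a half-line.
\end{proof}

Next we bound the oscillation of $u$. The stress enters only through a logarithm.

\begin{lemma}\label{osc}
Let $u$ be a solution in $B_r$, let $\lambda>0$, and put
\[
\mathcal D=\fint_{B_r}\Big(\frac t\lambda-1\Big)_+dx,\qquad\mathcal T=\fint_{B_r}\max\Big\{1,\frac{st}{\lambda\varphi'(\lambda)}\Big\}\,dx .
\]
Then
\[
\osc_{B_{r/2}}u\le c\lambda r\big(1+\mathcal D\log^{4n}(e\mathcal T)\big).
\]
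If $N=1$, the logarithmic factor can be omitted.
\end{lemma}

\begin{proof}
By \eqref{sc} we may assume $r=\lambda=\varphi'(1)=1$.

\medskip
\emph{Step 1: a De Giorgi lemma.} We claim that there is $\eps=\eps(n)>0$ such that
\begin{equation}\label{dg}
|u|\le1\ \text{in }B_1,\quad|\{|u|>\tfrac14\}\cap B_1|\,\log^{4n}(e\mathcal T)\le\eps\quad\Longrightarrow\quad|u(0)|\le\tfrac38 .
\end{equation}
Put $\hat s=\max\{s,1\}$ and $\hat t=\max\{t,1\}$. For $0\le y\le1/8$ define
\[
A(y)=B_{1-y}\cap\{|u|>\tfrac14+y\},\qquad a(y)=|A(y)|,\qquad E(y)=\int_{A(y)}\hat s\hat t\,dx .
\]
Given $\delta>0$ with $y+\delta\le1/8$, let $\eta$ be a standard cut-off between $B_{1-y-\delta}$ and $B_{1-y}$. Let $\chi$ increase linearly from $0$ to $1$ on $[\frac14+y,\frac14+y+\delta]$ and be constant on either side.

Test \eqref{EL} with $\eta\chi(|u|)u$; the term containing $\chi'$ is nonnegative. Also apply Sobolev's inequality to $\eta\chi(|u|)$. We get
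\begin{equation}\label{dg1}
E(y+\delta)\le\frac c\delta\int_{A(y)}\hat s\,dx,\qquad a(y+\delta)^{1-1/n}\le\frac c\delta\int_{A(y)}\hat t\,dx .
\end{equation}
Multiplying these inequalities and using \eqref{cheb}, we see that $\Pi:=Ea^{1-1/n}$ satisfies
\[
\Pi(y+\delta)\le c_0\,\delta^{-2}a(y)^{1/n}\,\Pi(y),\qquad c_0=c_0(n).
\]
Let $y_0=0$ and $y_{j+1}=y_j+(2c_0)^{1/2}a(y_j)^{1/(2n)}$. As long as $y_j\le1/8$, we have
\[
a(y_j)^2\le c\,\Pi(y_j)\le c\,2^{-j}\mathcal T,\qquad a(y_j)\le a(0).
\]
Thus the sum of the increments is at most
\[
c\,a(0)^{1/(4n)}\sum_{j\ge0}\min\{1,2^{-j}\mathcal T\}^{1/(8n)}\le c\,a(0)^{1/(4n)}\log(e\mathcal T)\le c\,\eps^{1/(4n)} .
\]
For small $\eps$ this is less than $1/8$. Hence $a(1/8)=0$, which proves \eqref{dg}.

If $N=1$, we compare with cones. Put $\Gamma(x)=\frac14+y+\delta^{-1}(|x|-1+y+\delta)_+$ and $A=B_1\cap\{|u|>\Gamma\}$, so that $A(y+\delta)\subset A\subset A(y)$. Testing with $(|u|-\Gamma)_+\operatorname{sgn}u$ gives $\int_Ast\,dx\le\delta^{-1}\int_As\,dx$. By \eqref{cheb}, $\int_At\,dx\le|A|/\delta$. The second inequality in \eqref{dg1} then yields
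\[
a(y+2\delta)^{1-1/n}\le c\,\delta^{-2}a(y).
\]
The standard iteration \cite[Lemma 7.1]{Gi} gives \eqref{dg} without the logarithm.

\medskip
\emph{Step 2: conclusion.} Subtract from $u$ its mean over $B_1$. By the potential estimate \cite[Lemma 7.16]{GT},
\[
|u(x)|\le c+c\int_{B_1}(t(y)-1)_+|x-y|^{1-n}\,dy .
\]
Hence there is $M_0=M_0(n)\ge1$ such that $|\{|u|>M/2\}\cap B_1|\le c\mathcal D/M$ for all $M\ge M_0$.

Let $\Theta$ be the maximum of $(1-|x|)^{n+1}|u(x)|$ on $\overline B_1$, attained at $x_0$. If $\Theta<M_0$ we are done. Otherwise put
\[
d=1-|x_0|,\qquad M=|u(x_0)|=\Theta d^{-n-1},\qquad\varrho=\frac{d}{2n+2}.
\]
Then $|u|\le2M$ in $B_\varrho(x_0)$. Rescale this ball by \eqref{sc}, with $\lambda=2M/\varrho\ge1$. The new solution satisfies $|\tilde u|\le1$ and $|\tilde u(0)|=1/2$. Moreover,
\[
|\{|\tilde u|>\tfrac14\}\cap B_1|\le c\,\mathcal Dd/\Theta,\qquad\tilde{\mathcal T}\le\varrho^{-n}\mathcal T .
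\]
By \eqref{dg},
\[
\Theta\le c\,\mathcal Dd\log^{4n}(cd^{-n}\mathcal T)\le c\,\mathcal D\log^{4n}(e\mathcal T).
\]
The logarithms are absent if $N=1$.
\end{proof}

The gradient bound of the next section depends on $\int st\,dx$. In cases (a) and (c) of Theorem \ref{lip}, this quantity is controlled by the energy.

\begin{lemma}\label{str}
\begin{itemize}
\item[(i)] Let $N=1$ and let $u$ be a solution in $B_r$ with $\fint_{B_r}\varphi(t)\,dx\le\varphi(\lambda)$. Then $\fint_{B_{r/4}}st\,dx\le c\lambda\varphi'(c\lambda)$.
\item[(ii)] Let $\varphi$ satisfy \eqref{G} with $\gamma=1/(7n)$, and let $u$ be a solution in $B_1$ with $\int_{B_1}\varphi(t)\,dx\le E$. Then $\int_{B_{1/2}}st\,dx\le C$, where $C$ depends only on $n$, $E$ and the constants in \eqref{G}.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Center the ball at the origin. By \eqref{cv1} we have $\mathcal D\le1$, so $\osc_{B_{r/2}}u\le c\lambda r$. For a suitable $\Lambda=c\lambda$, the function
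\[
\Gamma(x)=\inf_{B_{r/2}}u-\lambda r+\Lambda(|x|-r/4)_+
\]
exceeds $u$ on $\partial B_{r/2}$. The set $A=B_{r/2}\cap\{u>\Gamma\}$ contains $B_{r/4}$. Testing with $(u-\Gamma)_+$ in $B_{r/2}$ and using \eqref{cv2}, we find
\[
\int_Ast\,dx\le\Lambda\int_As\,dx\le\frac12\int_Ast\,dx+\Lambda\varphi'(2\Lambda)|A| ,
\]
and (i) follows.

(ii) Put $\mathcal S(R)=\int_{B_R}st\,dx$ for $R\le1$. Suppose that $R\ge1/2$ and $\ell:=\log\mathcal S(R)\ge\ell_*$, where $\ell_*$ is large in terms of the data. Set $r=\ell^{-2}$ and define $\lambda$ by $\varphi(\lambda)=\ell^{6n+1}$.

On any ball $B_r(x)\subset B_R$, \eqref{cv1} gives $\mathcal D\le cE\ell^{-4n-1}$ and $\mathcal T\le ce^\ell$. By Lemma \ref{osc}, $\osc_{B_{r/2}(x)}u\le c\lambda r$. Test \eqref{EL} with $\eta(u-u(x))$, where $\eta$ is a cut-off between $B_{r/4}(x)$ and $B_{r/2}(x)$. By \eqref{cv2} and \eqref{cv1},
\[
\int_{B_{r/4}(x)}st\,dy\le c\lambda\int_{B_{r/2}(x)}s\,dy\le\int_{B_{r/2}(x)}\big(2^{-n-2}st+\varphi(c\lambda)\big)\,dy .
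\]
We integrate over $x\in B_{R-r}$ and use \eqref{G}. Since $6n+1<7n$,
\[
\mathcal S(R-2\ell^{-2})\le\tfrac14e^\ell+c\exp\big(C\ell^{(6n+1)/(7n)}\big)\le\tfrac12\mathcal S(R).
\]
Starting from $R=1$, repeat this step until $\mathcal S<e^{\ell_*}$. Each step lowers $\ell$ by at least $\log2$. The total loss of radius is therefore at most $2\sum_{i\ge0}(\ell_*+i\log2)^{-2}\le1/2$, and so $\mathcal S(1/2)\le e^{\ell_*}$.
\end{proof}

\section{Proof of Theorem \ref{lip}}\label{p1}

The core of the proof is the following lemma. Its assumption \eqref{win} says that, over a short range of values of $s$, the graph of $\varphi'$ stays to the left of a steep curve through $(1,1)$. Nothing else is required of the graph, either within this range or above it.

\begin{lemma}\label{core}
There are $\eps_0,\eps_1\in(0,1)$, depending only on $n$, with the following property. Let $\varphi$ be regular with $\varphi'(1)=1$, let $\kappa\in(0,1)$, and assume that
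\begin{equation}\label{win}
e^{-\kappa}\le\varphi'(\tau)\le1\quad\Longrightarrow\quad\tau\ge\tfrac14\quad\text{and}\quad1-\tau\ge\kappa\,|\log\varphi'(\tau)| .
\end{equation}
If $u$ is a solution in $B_3$ such that
\[
|u|\le\eps_0\ \text{ in }B_3,\qquad\int_{B_3}st\,dx\le\eps_1\kappa^{8n},
\]
then $s(0)\le e^{-\kappa/4}$.
\end{lemma}

\begin{proof}
We divide the proof into five steps.

\medskip
\emph{Step 1: the level sets.} Let $K=K(n)\ge1$ be the constant chosen in Step 4, and set $\eps_0=1/(4K)$. Define
\[
\psi=\tfrac12(1-|x|^2)+K|u|^2,\qquad W=\psi+\kappa^{-1}\min\{\sigma,0\},
\]
with $W=-\infty$ where $t=0$. Then $\psi<1$, $\psi(0)\ge1/2$, and $\{\psi>0\}\subset B_{3/2}$. Moreover,
\begin{equation}\label{dpsi}
D\psi=-x+tz,\qquad z:=2K\nu^Tu,\qquad|z|\le\tfrac12 .
\end{equation}
For $k\ge0$ put
\begin{gather*}
U_k=\{\psi>k\},\qquad A_k=\{W>k\},\qquad H_k=U_k\cap\{t\ge1\}\subset A_k,\\
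\mu(k)=\int_{A_k}st\,dx,\qquad m(k)=\int_{H_k}st\,dx .
\end{gather*}
On $U_k$ define the function $t_k$ by $\log\varphi'(t_k)=\kappa(k-\psi)$. Then $A_k=U_k\cap\{t>t_k\}$. By \eqref{win},
\begin{equation}\label{low}
t\ge\tfrac14,\qquad s\ge e^{-1}\qquad\text{on }A_k .
\end{equation}

Given $\rho\in(0,1)$, we say that $P(k,\rho)$ holds if
\[
\mu(k)\le|B_\rho|\qquad\text{and}\qquad\fint_{B_\varrho(x)}st\,dy\le2\quad\text{for all }x\in U_k,\ \rho\le\varrho\le1 .
\]
In this case Lemma \ref{osc}, applied with $\lambda=1$, gives $L=L(n)\ge1$ such that
\begin{equation}\label{nl}
|u(x)-u(y)|+|\psi(x)-\psi(y)|\le L(|x-y|+\rho)\quad\text{for }x\in U_k,\ |x-y|<\tfrac12 .
\end{equation}

In Steps 2--4 we assume $P(k,\rho)$ and take $\delta\in(0,1)$ such that
\begin{equation}\label{dr}
\sqrt\rho\le r:=\delta/(10L).
\end{equation}
By \eqref{nl},
\begin{equation}\label{sl}
|\psi-\psi(x)|\le\delta/2\quad\text{in }B_{4r}(x),\ \text{for every }x\in U_k .
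\end{equation}
Our goal is the decay estimate
\begin{equation}\label{dec}
\mu(k+5\delta)+m(k+4\delta)\le c\,\kappa^{-4}\delta^{-7}\sqrt\rho\,\mu(k).
\end{equation}

\medskip
\emph{Step 2: the increment of $t$ is small.} We prove that
\begin{equation}\label{E}
\mathcal E:=\int_{A_{k+3\delta}}s\,(t-t_{k+3\delta})\,dx+m(k+3\delta)\le c\,\kappa^{-3}\delta^{-3}\sqrt\rho\,\mu(k).
\end{equation}
Fix $x_0\in U_{k+3\delta}$; all balls in this step without an indicated center are centered at $x_0$. Define the constants $\sigma_*$ and $t_*$ by
\[
\sigma_*=\log\varphi'(t_*)=\kappa(k+\delta-\psi(x_0))\in(-\kappa,-2\kappa\delta).
\]
By \eqref{sl}, we have $B_{4r}\subset U_k$, and the set $A_*:=B_{4r}\cap\{t>t_*\}$ is contained in $A_k$. Also by \eqref{sl},
\begin{equation}\label{cmp}
\sigma\ge\sigma_*+\kappa\delta\quad\text{and}\quad t_{k+3\delta}\ge t_*\qquad\text{on }B_r\cap A_{k+3\delta}.
\end{equation}
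Put $\mu_*=\int_{A_*}st\,dx\le|B_\rho|$, and let $\bar u(x)$ be the mean of $u$ over $B_{\sqrt\rho}(x)$. On $B_{2r}$, \eqref{nl} and \eqref{low} give
\[
|u-\bar u|\le c\sqrt\rho,\qquad|D\bar u|\le t_*+\frac{e\mu_*}{|B_{\sqrt\rho}|}\le t_*+e\sqrt\rho .
\]

Let $\eta$ be a cut-off between $B_r$ and $B_{2r}$. Let $\chi$ increase linearly from $0$ to $1$ on $[\sigma_*,\sigma_*+\kappa\delta]$ and be constant on either side. Testing \eqref{EL} with $\eta\chi(\sigma)(u-\bar u)$ yields
\[
\int\eta\chi s\,(t-\nu:D\bar u)\,dx=-\int s\,(u-\bar u)\cdot\big(\chi\,\nu D\eta+\eta\chi'\,\nu D\sigma\big)\,dx .
\]
We use the first inequality in \eqref{id1}, then \eqref{low}, H\"older's inequality and \eqref{cac2}, to obtain
\begin{equation}\label{loc}
\int\eta\chi s\,(t-t_*)\,dx\le c\sqrt\rho\int_{A_*\cap B_{2r}}s\Big(\frac1r+\frac{|D\nu|}{\kappa\delta}\Big)dx\le\frac{c\sqrt\rho}{\kappa\delta^2}\,\mu_* .
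\end{equation}
By \eqref{cmp}, the left side bounds the integral of $s(t-t_{k+3\delta})$ over $B_r\cap A_{k+3\delta}$. On $B_r\cap H_{k+3\delta}$, \eqref{win} gives
\[
t-t_*\ge(1-t_*)\,t\ge2\kappa^2\delta\,t ,
\]
so \eqref{loc} controls the integral of $st$ over this set as well.

Now let $x_0$ range over a maximal $r$-separated subset of $U_{k+3\delta}$. The balls $B_r(x_0)$ cover $U_{k+3\delta}$, and the balls $B_{4r}(x_0)$ have bounded overlap. Summing gives \eqref{E}.

\medskip
\emph{Step 3: the error terms.} Put
\[
l=k+4\delta,\qquad v=(W-l)_+,\qquad G=A_l\cap\{t<1\},\qquad\mathcal R=\delta^{-2}\mathcal E .
\]
The function $v$ is Lipschitz, takes values in $[0,1]$, and has compact support in $B_3\cap\{t>0\}$. The set $A_l$ is the disjoint union of $G$ and $H_l$. We have $Dv=D\psi+\kappa^{-1}D\sigma$ on $G$, and $Dv=D\psi$ a.e.\ on $H_l$.

Let $\theta=\min\{1,(2-t)_+\}$. By \eqref{sl}, the cut-off $(1-\dist(\cdot,U_l)/r)_+$ vanishes outside $U_{k+3\delta}$. Lemma \ref{cac} therefore gives
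\begin{equation}\label{top}
\int_{H_l}\big(st(1+|D\nu|^2)+|J\cdot D\theta|\big)\,dx\le c\mathcal R .
\end{equation}

We claim that, for $Y\in\{x,\,gx,\,z,\,gz\}$, $i\in\{1,2\}$, $j\in\{0,1\}$ and $\eps\in(0,1)$,
\begin{equation}\label{err}
\Big|\int_Gv^ist^j\,Dt\cdot Y\,dx\Big|\le\eps\int_Gv^2|D\nu|^2\,dx+\frac c\eps\,\mathcal R .
\end{equation}
To see this, define
\[
\Phi(\tau,p)=\int_0^{\min\{\tau,1\}}\big(p+\kappa^{-1}\log\varphi'(y)-l\big)_+^i\,\varphi'(y)\,y^j\,dy .
\]
The function $\Phi(t,\psi)$ is Lipschitz and vanishes outside $A_l$, and
\[
D(\Phi(t,\psi))=\mathbf 1_G\,v^ist^jDt+\Phi_p(t,\psi)D\psi\quad\text{a.e.}
\]
On $A_l$ put $\Delta=\min\{t,1\}-t_l\in[0,1]$. There we have $0\le\Phi\le v\Delta$ and $0\le\Phi_p\le2\Delta$. By \eqref{dpsi} and \eqref{low}, we also have
\[
|Y|\le2,\qquad|D\psi|\le ct,\qquad|\dv Y|\le c(t+|D\nu|)\qquad\text{on }A_l .
\]
Integrating by parts, we see that the left side of \eqref{err} is at most
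\[
c\int_{A_l}\Delta\,(t+v|D\nu|)\,dx .
\]
The part over $H_l$ is bounded by \eqref{top}. On $G$ we use Young's inequality together with $\int_G\Delta\,dx\le e\mathcal E$, which holds because $t_l\ge t_{k+3\delta}$. This proves \eqref{err}.

\medskip
\emph{Step 4: the Bernstein argument.} Multiply $\dv J\ge st|D\nu|^2$ by $\theta v^2/2$ and integrate by parts. Since $t\le2$ on the support of $\theta$, the terms over $H_l$ are controlled by \eqref{id1} and \eqref{top}. Hence
\begin{equation}\label{b1}
\frac12\int_Gv^2st|D\nu|^2\,dx+\int_Gv\,J\cdot Dv\,dx\le c\mathcal R .
\end{equation}
On $G$ we have $D\sigma=\kappa(Dv-D\psi)$, so
\begin{align*}
J\cdot Dv&=\kappa st\,g(Dv-D\psi)\cdot Dv+s(I-g)Dt\cdot(\kappa^{-1}D\sigma+D\psi)\\
&\ge-\kappa st\,gD\psi\cdot Dv+s\,Dt\cdot(I-g)D\psi .
\end{align*}
By \eqref{dpsi}, the contribution of the last term to \eqref{b1} is a sum of integrals of the type \eqref{err}, with $i=1$.

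To handle the other term, put $\bar s=\min\{s,1\}$, $\bar t=\min\{t,1\}$ and
\[
X=\bar s\bar t\,g(-x+\bar tz).
\]
On $G$ we have $X=st\,gD\psi$. Almost everywhere on $H_l$ we have $|X\cdot Dv|+|\dv X|\le c(t+|D\nu|)$. We integrate $D(v^2/2)\cdot X$ by parts over $A_l$ and use \eqref{top}, to get
\begin{equation}\label{b2}
-\kappa\int_Gst\,v\,gD\psi\cdot Dv\,dx\ge\frac\kappa2\int_Gv^2\dv X\,dx-c\mathcal R .
\end{equation}
On $G$,
\[
\dv X=s\,Dt\cdot(-gx+2t\,gz)+st\big[gD\sigma\cdot(-x+tz)-\dv(gx)+t\dv(gz)\big].
\]
The first term again produces integrals of the type \eqref{err}, now with $i=2$. Since $K|u|\le1/4$, we have
\[
|gD\sigma|+|\dv(gx)-1|+\big|\dv(gz)-2Kt|g|^2\big|\le c|D\nu| ,
\]
with $c$ independent of $K$. Recall that $t\ge1/4$ and $|g|^2\ge1/n$. The square bracket is therefore at least
\[
\frac K{8n}-1-c_1|D\nu| ,
\]
where $c_1=c_1(n)$ does not depend on $K$. We now fix $K=8n(2+c_1^2)$. Using $\kappa c_1|D\nu|\le\frac12|D\nu|^2+\frac12\kappa c_1^2$, we deduce from \eqref{err}--\eqref{b2} that
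\[
\frac12\int_Gv^2st\Big(\frac12|D\nu|^2+\kappa\Big)dx\le c\,\eps\int_Gv^2|D\nu|^2\,dx+\frac c\eps\,\mathcal R .
\]
By \eqref{low}, a small $\eps=\eps(n)$ allows us to absorb the first term on the right. Thus $\kappa\int_Gv^2\,dx\le c\mathcal R$.

Finally, $v\ge\delta$ on $A_{k+5\delta}$ and $st\le1$ on $G$. Hence
\[
\mu(k+5\delta)+m(l)\le2m(l)+\delta^{-2}\int_Gv^2\,dx\le c\,\kappa^{-1}\delta^{-4}\mathcal E ,
\]
and \eqref{dec} follows from \eqref{E}.

\medskip
\emph{Step 5: iteration.} Set
\[
\delta_j=2^{-j}/40,\qquad k_0=0,\qquad k_{j+1}=k_j+5\delta_j,\qquad\rho_j=\eps_2\,\kappa^82^{-14j},
\]
so that $k_j\uparrow1/4$. Choose $\eps_2=\eps_2(n)$ so small that, for every $j$, the pair $(\delta_j,\rho_j)$ satisfies \eqref{dr} and the factor $c\kappa^{-4}\delta_j^{-7}\sqrt{\rho_j}$ in \eqref{dec} is at most $2^{-14n}$. If $\eps_1\le|B_1|\eps_2^n$, then $P(0,\rho_0)$ holds.

Assume $P(k_j,\rho_j)$. By \eqref{dec},
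\[
\mu(k_{j+1})+m(k_j+4\delta_j)\le|B_{\rho_{j+1}}| .
\]
Let $x\in U_{k_{j+1}}$ and $\rho_{j+1}\le\varrho\le\rho_j$. By \eqref{sl}, $B_\varrho(x)\subset U_{k_j+4\delta_j}$. Since $st<1$ where $t<1$,
\[
\fint_{B_\varrho(x)}st\,dy\le1+\frac{m(k_j+4\delta_j)}{|B_\varrho|}\le2 .
\]
The radii $\varrho\ge\rho_j$ are covered by $P(k_j,\rho_j)$. Therefore $P(k_{j+1},\rho_{j+1})$ holds.

By induction, $\mu(1/4)=0$. The set $A_{1/4}$ is open, so it is empty by \eqref{low}. Since $\psi(0)\ge1/2$, we conclude that $s(0)\le e^{-\kappa/4}$.
\end{proof}

Every graph has a piece of the type \eqref{win} at a controlled height. This leads to the a priori estimate.

\begin{proposition}\label{apr}
Let $\beta=1/(16n)$. There is $c_*=c_*(n)$ with the following property. If $u$ is a solution in $B_r(x_0)$ and
\[
\fint_{B_r(x_0)}st\,dx\le\lambda\varphi'(\lambda),\qquad\varphi'(T)\ge c_*\varphi'(c_*\lambda),
\]
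then
\[
s(x_0)\le e^{-\kappa_0/4}\varphi'(4T),\qquad\text{where }\ \kappa_0=\frac\beta8\Big(\frac{\lambda\varphi'(\lambda)}{4T\varphi'(4T)}\Big)^{\beta}.
\]
\end{proposition}

\begin{proof}
After scaling and subtracting a constant, we may assume $x_0=0$, $r=6$, $\lambda=\varphi'(1)=1$ and $u(0)=0$. By Lemma \ref{osc}, $|u|\le c$ in $B_3$.

Let $j_0=j_0(n)$ be a large integer. Choose $c_*\ge2^{j_0}$ with $\log c_*>\sum_{j\ge0}2^{-\beta j}$. Since $\varphi'(T)\ge c_*\varphi'(2^{j_0})$, there is $j\ge j_0$ with $2^j<T$ and
\begin{equation}\label{blk}
\log\varphi'(2^{j+1})-\log\varphi'(2^j)\ge2^{-\beta j}.
\end{equation}
Let $b$ be a maximum point of
\[
\tau\mapsto\log\tau+\tfrac12\varphi'(\tau)^{-\beta}\qquad\text{on }[2^j,2^{j+2}].
\]
As $\varphi'\ge1$ on this interval and $\frac12<\log2$, we have $2^{j+1}<b<4T$. Put
\[
\kappa=\frac\beta8\big(b\varphi'(b)\big)^{-\beta}\in[\kappa_0,2^{-\beta j}].
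\]
If $e^{-\kappa}\varphi'(b)\le\varphi'(\tau)\le\varphi'(b)$, then \eqref{blk} gives $\tau\ge2^j\ge b/4$. For such $\tau$, the maximality of $b$ gives
\[
1-\frac\tau b\ge\frac14\log\frac b\tau\ge\frac18\big(\varphi'(\tau)^{-\beta}-\varphi'(b)^{-\beta}\big)\ge\kappa\log\frac{\varphi'(b)}{\varphi'(\tau)} .
\]

Now apply \eqref{sc} with $r=1$ and $\lambda=b$. The function $\tilde\varphi$ satisfies \eqref{win}, and
\[
|\tilde u|\le\frac cb\ \text{ in }B_3,\qquad\int_{B_3}\tilde s\tilde t\,dx\le\frac c{b\varphi'(b)},\qquad\kappa^{8n}=\Big(\frac\beta8\Big)^{8n}\big(b\varphi'(b)\big)^{-1/2}.
\]
Since $b\varphi'(b)\ge b\ge2^{j_0}$, the assumptions of Lemma \ref{core} hold if $j_0$ is large enough. Hence $s(0)\le e^{-\kappa/4}\varphi'(b)\le e^{-\kappa_0/4}\varphi'(4T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
Fix $B_R\Subset\Omega$ and apply Lemma \ref{app} on $B=B_{7R/8}$. We take $q>1$ in case (b), and $q=1$ in cases (a) and (c). We claim that there is $\lambda_1$, with $\varphi'(\lambda_1)>0$, such that for all large $j$
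\begin{equation}\label{unif}
\fint_{B_{R/16}(x)}s_jt_j\,dy\le\lambda_1\varphi_j'(\lambda_1)\qquad\text{for every }x\in B_{R/2}.
\end{equation}
In case (b) this follows from parts (i) and (ii) of Lemma \ref{app}. In cases (a) and (c) we use in addition Lemma \ref{str} on $B_{R/4}(x)$; in case (c) we first rescale by $v_j(x+\varrho\,\cdot)/\varrho$, $\varrho=R/4$, which does not change $\varphi_j$.

Under \eqref{mean}, the argument for (b) with $q=2$ and \eqref{cv1} show that we can take $\lambda_1=c\lambda$. If $N=1$, Lemma \ref{str}(i) gives the same value of $\lambda_1$ under the weaker assumption $\fint_{B_R}\varphi(|Du|)\,dx\le\varphi(\lambda)$.

Let $T$ satisfy $\varphi'(T)\ge2c_*\varphi'(c_*\lambda_1)$. Such a $T$ exists because $\varphi$ is superlinear. For large $j$, Proposition \ref{apr} applies to $v_j$ at every point of $B_{R/2}$. The corresponding numbers $\kappa_0$ converge to a positive limit, and $\varphi_j'(4T)\to\varphi'(4T)$. Hence there is $S<\varphi'(4T)$ such that $s_j\le S$ in $B_{R/2}$ for all large $j$. By Lemma \ref{app}(iii), $|Du|\le4T$ a.e.\ in $B_{R/2}$. This proves both the local Lipschitz continuity and \eqref{est}.
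\end{proof}

\begin{proof}[Proof of Corollary \ref{om}]
In this proof, constants may also depend on $p_1$, $p_2$ and $C_0$. By \eqref{cv1} and \eqref{dbl}, $\varphi'(\Lambda\tau)\ge c^{-1}\Lambda^{p_1-1}\varphi'(\tau)$ for all $\Lambda\ge1$. We can thus take $T=c\lambda$ in \eqref{est}, with equality in \eqref{mean}, and \eqref{ref} follows.

Let $u$ be an $\omega$-minimizer and $B_r\Subset\Omega$. Let $v$ minimize $\mathcal F(\cdot,B_r)$ with the boundary values of $u$. By \eqref{dbl} we can fix $\eps\in(0,1)$ such that $\varphi(2\eps\tau)\le\frac\eps2\varphi(\tau)$ for all $\tau$. Consider
\[
Q=\eps\varphi(|Du|)+(1-\eps)\varphi(|Dv|)-\varphi(|\eps Du+(1-\eps)Dv|)\ge0 .
\]
The minimality of $v$ and the $\omega$-minimality of $u$ give
\[
\int_{B_r}Q\,dx\le\eps\big(\mathcal F(u,B_r)-\mathcal F(v,B_r)\big)\le\eps\,\omega(r)\,\mathcal F(u,B_r).
\]
Where $|Dv|\le\eps|Du|$ we have $Q\ge\frac\eps2\varphi(|Du|)$, and elsewhere $\varphi(|Du|)\le c\varphi(|Dv|)$. Applying \eqref{ref} to $v$, we obtain
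\[
\mathcal F(u,B_\varrho)\le c\big((\varrho/r)^n+\omega(r)\big)\mathcal F(u,B_r)\qquad\text{for }\varrho\le r/4 .
\]
By the usual iteration, for every $\beta\in(0,1)$ the quantity $\varrho^{1-\beta}\fint_{B_\varrho}\varphi(|Du|)\,dx$ is locally uniformly bounded. Since $\tau\le C(1+\varphi(\tau))$, Morrey's lemma gives $u\in C^{0,\beta}_{\loc}$.
\end{proof}

\section{Proof of Theorem \ref{cex}}\label{p2}

We construct boundary data for which \emph{every} competitor of finite energy is irregular. As in the classical examples of the Lavrentiev phenomenon \cite{Zh,ELM}, the obstruction is a divergence-free field. It suffices to treat $N=2$, since we can add zero components to the boundary datum. We write $x=(x',y)\in\R^2\times\R^{n-2}$, denote by $D'$ the gradient in $x'$, and set $\Omega=\{|x'|<1,\ |y|<1\}$.

\medskip
\emph{Step 1: the building block.} For an integer $k\ge2$ and polar coordinates $(r,\vartheta)$ in $\R^2$, let
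\[
V_k(x')=\frac r{\sqrt{1+k^2}}\,(\cos k\vartheta,\sin k\vartheta).
\]
We have $\Delta V_k=(1-k^2)V_k/r^2$ and $\partial_rV_k=V_k/r$. Hence, in the unit disc,
\begin{equation}\label{cal}
|D'V_k|=1,\qquad|V_k|\le\frac1k,\qquad\dv\big(r^{k^2-1}D'V_k\big)=0 .
\end{equation}

\medskip
\emph{Step 2: the function $\varphi$.} We choose a rapidly increasing sequence $T_j$, $j\ge1$, and put
\[
k_j=\big\lceil T_j^{3/(2(n-2))}\big\rceil,\qquad S_j=3^{k_j^2},\qquad S_0=T_0=0 .
\]
Precisely, we require
\begin{gather*}
T_j>T_{j-1}+1,\qquad S_j>S_{j-1}+1,\qquad(S_{j-1}+1)T_j+1\le T_j^{5/4},\\
\sum_jT_j^{-1/4}<\infty,\qquad\sum_jk_j^{-1}<\frac1{12}.
\end{gather*}
Take a smooth $\varphi$ with $\varphi(0)=\varphi'(0)=0$, $\varphi''>0$ and
\[
\varphi'(T_j-1/S_j)=S_{j-1}+1,\qquad\varphi'(T_j)=S_j .
\]
Then \eqref{phi} holds, and
\begin{equation}\label{pj}
\varphi(T_j)\le T_j^{5/4},\qquad\varphi(\tau)\ge S_j(\tau-T_j)_+ .
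\end{equation}
On the interval $[T_j-1/S_j,\,T_{j+1}-1/S_{j+1}]$ we have
\[
\log\varphi'(\tau)\le ck_j^2\le c(1+\tau)^{3/(n-2)} .
\]
Since $1+\tau\le C(1+\varphi(\tau))$, condition \eqref{G} holds with $\gamma=3/(n-2)$.

\medskip
\emph{Step 3: the boundary datum.} Choose points $y_j$ such that the balls $\{|y-y_j|<3/k_j\}$ are pairwise disjoint and contained in $\{|y|<1/2\}$. Let
\[
\zeta(y)=\cos\big(\min\{\pi/2,(|y|-1)_+\}\big),
\]
so that $\zeta^2+|D\zeta|^2\le1$. Define
\[
u_0(x)=\sum_jT_j\,\zeta\big(k_j(y-y_j)\big)V_{k_j}(x').
\]
The terms have disjoint supports. By \eqref{cal}, the gradient of the $j$-th term is bounded by $T_j$. Thus \eqref{pj} gives
\[
\mathcal F(u_0,\Omega)\le c\sum_jT_j^{5/4}k_j^{2-n}\le c\sum_jT_j^{-1/4}<\infty .
\]
By the direct method, $\mathcal F(\cdot,\Omega)$ has a minimizer $u$ in $u_0+W^{1,1}_0(\Omega,\R^2)$. It has finite energy, and it is a local minimizer.

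\medskip
\emph{Step 4: irregularity.} Put $Z_j=\{|x'|<1,\ |y-y_j|<1/k_j\}$ and
\[
f_j=T_j-D'V_{k_j}:D'u .
\]
On $Z_j$ we have $u_0=T_jV_{k_j}$, so $f_j=D'V_{k_j}:D'(u_0-u)$ there. By \eqref{cal},
\[
\int_{Z_j}r^{k_j^2-1}f_j\,dx=0 .
\]
Since $-f_j\le|Du|-T_j$, it follows from \eqref{pj} that
\[
\int_{Z_j}r^{k_j^2-1}(f_j)_+\,dx\le\int_\Omega(|Du|-T_j)_+\,dx\le\frac{\mathcal F(u,\Omega)}{S_j}.
\]
Fix $0\le\eta\in C_c^\infty(\{1/2<|x'|<3/4\})$ with mean value one over the unit disc. Then
\[
\fint_{Z_j}\eta f_j\,dx\le c\,k_j^{n-2}(2/3)^{k_j^2}\,\mathcal F(u,\Omega)\to0 .
\]
Consequently, for large $j$,
\begin{equation}\label{fin}
\fint_{Z_j}\eta\,D'V_{k_j}:D'u\,dx\ge T_j-1 .
\end{equation}
The integrand is supported in the compact set $\Sigma=\{|x'|\le3/4,\ |y|\le1/2\}\subset\Omega$. Therefore $Du\notin L^\infty(\Sigma)$.

Finally, $|\dv(\eta D'V_k)|\le ck$. Integrating by parts with respect to $x'$ in \eqref{fin}, we obtain
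\[
\|u\|_{L^\infty(\Sigma)}\ge\frac{T_j-1}{c\,k_j}.
\]
If $n\ge4$, then $k_j\le T_j^{3/4}+1$ and the right side tends to infinity. This completes the proof. \qed

\begin{remark}
Theorems \ref{lip} and \ref{cex} leave open whether vector-valued minimizers in dimension $n=2$ are locally Lipschitz under \eqref{phi} alone. For $n\ge3$ they place the critical exponent in \eqref{G} between $1/(7n)$ and $3/(n-2)$; we have not tried to optimize either bound.
\end{remark}

\end{document}
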